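# Prioritized dimension reduction and almost isometric extensions

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study Euclidean embeddings in which the early points of a sequence may use only a few coordinates. We show that every sequence in Hilbert space embeds into $\ell_2$ with distortion $1+\epsilon$ so that the $j$-th point uses only the first $(\log j)^{1+o(1)}$ coordinates. This answers a question of Elkin, Filtser and Neiman. We also show that $e^{\Omega(1/\sqrt\epsilon)}\log j$ coordinates are necessary. The main tool is a sharp, dimension-free extension theorem for almost isometric maps, previously known for the line.

## 1 Introduction

Two classical theorems underlie much of the algorithmic geometry of Euclidean spaces. By the lemma of Johnson and Lindenstrauss [JL], any $N$ points embed with distortion $1+\epsilon$ in dimension $O(\epsilon^{-2}\log N)$. By Kirszbraun's theorem [Kir], a Lipschitz map from a subset of a Hilbert space into a Hilbert space extends to the whole space with the same Lipschitz constant. This paper concerns a problem that needs both.

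Suppose that the points $x_1,x_2,\ldots$ are listed in order of importance. An embedding $\Phi$ into $\ell_2$ has *prioritized dimension* $\beta$ if, for every $j$, the vectors $\Phi(x_1),\ldots,\Phi(x_j)$ are supported on the first $\beta(j)$ coordinates. Elkin, Filtser and Neiman [EFN] asked for a prioritized Johnson–Lindenstrauss lemma. The goal is distortion $1+\epsilon$, with $\beta(j)$ polylogarithmic in $j$ and independent of the total number of points.

The difficulty resembles that of online embedding: once the first points are confined to a small subspace, all later points must be fitted around them. Given $A\subseteq B$ and a map $f$ from $A$ to a Hilbert space $H'$, an *outer extension* of $f$ is a map $g:B\to H'\oplus K$, for some Hilbert space $K$, with $g(a)=(f(a),0)$ for all $a\in A$.

The *distortion* of a map is the product of its expansion and its contraction. It is convenient to work with squared distances, so we call $g$ *$\eta$-accurate* if for all $x,y$
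$$\Big|\,\|g(x)-g(y)\|^2-\|x-y\|^2\Big|\;\le\;\eta\,\|x-y\|^2 .$$
For $\eta\le 1/2$, such a map has distortion $1+O(\eta)$. Conversely, a map of distortion $1+\epsilon\le2$ is $3\epsilon$-accurate after scaling.

### 1.1 Previous Work

The prioritized version of Bourgain's theorem in [EFN] has polylogarithmic distortion and dimension. For Euclidean inputs, the best result known to us is due to Mahabadi, Makarychev, Makarychev and Razenshteyn [MMMR]. It has distortion $O(\log\log j)$ on the first $j$ points and prioritized dimension $O(\log^{3+\gamma}j)$. Its proof iterates their theorem that a map of distortion $D$ between subsets of Euclidean spaces has an outer extension of distortion $3D$.

To avoid the growing distortion, one would like almost isometric maps to have almost isometric outer extensions. For maps of distortion $1+\epsilon$, [MMMR] proved this in two cases.

1. A single point can be added with distortion $1+O(\sqrt\epsilon)$.
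2. A map from a subset of $\mathbb R$ into $\mathbb R$ has an outer extension $\mathbb R\to\mathbb R^2$ of distortion $1+O(1/\log^2(1/\epsilon))$. This rate is optimal, however many coordinates are added.

Higher dimensions were left open. The terminal embeddings of Narayanan and Nelson [NN] preserve all distances to $N$ given points in dimension $O(\epsilon^{-2}\log N)$, but not the distances among the other points. Prioritized dimension in $\ell_\infty$ is studied in [FGK].

A related result is the lower bound of Newman and Rabinovich for online embeddings into $\ell_2$ ([NR2, Theorem 2.1], going back to [NR1]). They repeatedly attach a 4-cycle to an edge that is already embedded, and the parallelogram law passes the stretch of that edge on to the new ones. Thus a signed quadratic inequality expresses how the committed part of an embedding constrains the rest.

In the same spirit, Section 2 applies the parallelogram law recursively to obtain a lower bound. Section 3 observes that signed quadratic inequalities are the only obstacles to an outer extension, and bounds what they can force.

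Other ingredients are also borrowed. The duality step follows [LLR] and [Ba]. The dyadic summation in Section 2 is familiar from the theory of quasi-linear maps [KP, Ka]. Treating the energy of a network as an analytic function of its conductances is a standard method for composite materials [GP].

### 1.2 Our Results

1. **Prioritized dimension reduction.** Every sequence in Hilbert space embeds into $\ell_2$ with distortion $1+\epsilon$ on all pairs, and with prioritized dimension
$$\beta(j)\;\le\;\ln j\cdot\exp\Big(O\big(\epsilon^{-1/2}+\epsilon^{-1/4}\sqrt{\ln\ln j}\,\big)\Big),\qquad j\ge 3 .$$
In particular, $\beta(j)\le e^{O(1/(\gamma\sqrt\epsilon))}(\ln j)^{1+\gamma}$ for every $\gamma\in(0,1]$.

2. **A lower bound.** The dimension $O(\epsilon^{-2}\log j)$ cannot be achieved. As $\epsilon\to0$, one needs $\beta(j)\ge e^{\Omega(1/\sqrt\epsilon)}\ln j$ for all $j\ge e^{C/\sqrt\epsilon}$. So the exponential dependence on $1/\sqrt\epsilon$ above is unavoidable.

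3. **Almost isometric extensions.** A map of distortion $1+\epsilon$ from any subset of a Hilbert space into a Hilbert space has an outer extension to the whole space of distortion $1+O(1/\log^2(1/\epsilon))$. The implied constant is absolute, and the rate matches the lower bound of [MMMR].

4. **Finite dimension.** If the domain lies in $\mathbb R^n$, the same bound holds with a number of new coordinates that depends only on $n$ and $\epsilon$.

**Open questions:** For fixed $\epsilon$, our bounds on $\beta(j)$ differ by a factor $(\log j)^{o(1)}$. We expect the lower bound to be the truth, but do not prove it. We also do not know whether $O(n)$ new coordinates suffice in item 4.

## 2 A lower bound on the prioritized dimension

**Theorem 2.1.** *Let $0<\epsilon\le1$, $h=\lfloor 1/(50\sqrt\epsilon)\rfloor$ and $s=2^h$. For every $j\ge 2^{17}s^2$ there is a finite sequence of points in Euclidean space with the following property. Under any embedding into Hilbert space of distortion at most $1+\epsilon$, the images of the first $j$ points span an affine subspace of dimension at least $(s\ln j)/30$.*

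*Proof.* Let $M=\lfloor (j-1)/s\rfloor$, so that $M\ge\sqrt j\ge256$. Take orthonormal vectors $e_{l,a}$ for $l\in[s]$ and $a\in[M]$. The points are all the sums
$$x_I=\sum_{l\in I}e_{l,a_l},\qquad I\subseteq[s],\quad a_l\in[M],$$
with $0$ and the $sM$ vectors $e_{l,a}$ listed first.

Let $g$ be a non-contracting embedding of expansion at most $1+\epsilon$, with $g(0)=0$. Let $V$ be the span of the vectors $g(e_{l,a})$, and let $D=\dim V$. We show that most of the points $g(x_{[s]})$ lie near a single translate of $V$.

The parallelogram law, in its exact form, says that for any quadrilateral $p_1p_2p_3p_4$ in Hilbert space
$$\sum\text{sides}^2-\sum\text{diagonals}^2=\|p_1-p_2+p_3-p_4\|^2 .$$
Let $I\subseteq[s]$ be a dyadic interval with halves $I',I''$. The points $0,x_{I'},x_I,x_{I''}$ form a square, whose squared sides and squared diagonals both sum to $2|I|$. Hence
$$\Omega_I:=g(x_I)-g(x_{I'})-g(x_{I''})\qquad\text{satisfies}\qquad\|\Omega_I\|^2\le6\epsilon|I| .$$

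Choose $a_1,\ldots,a_s$ independently and uniformly. Let $Z_t$ be the sum of $\Omega_I$ over the dyadic intervals of length $2^t$, and let $Z=Z_1+\cdots+Z_h$. By telescoping,
$$g(x_{[s]})=\sum_{l}g(e_{l,a_l})+Z\;\in\;V+Z .$$
The summands of $Z_t$ are independent, so $\mathbb E\|Z_t-\mathbb EZ_t\|^2\le6\epsilon s$. Therefore
$$\big(\mathbb E\|Z-\mathbb EZ\|^2\big)^{1/2}\le h\sqrt{6\epsilon s}\le\sqrt s/20 .$$
By Chebyshev's inequality, at least $\frac34M^s$ of the points $x_{[s]}$ are mapped within $\sqrt s/10$ of $V+\mathbb EZ$. Call these points *good*.

The projections of the images onto $V$ lie in a ball of radius $2\sqrt s$. This ball can be covered by $41^D$ balls of radius $\sqrt s/10$. If two good points project into the same small ball, their images are at distance at most $2\sqrt s/5$. Since $g$ does not contract, their sequences $(a_l)$ differ in at most $s/2$ places. Each small ball thus accounts for at most $2^sM^{s/2}$ good points, and
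$$\tfrac34M^s\le41^D\,2^sM^{s/2}.$$
As $M^{1/4}\ge4$, this gives $41^D\ge M^{s/4}$. Hence $D\ge(s\ln M)/15\ge(s\ln j)/30$. ∎

## 3 Outer extensions of almost isometric maps

The main result of this section is:

**Theorem 3.1.** *Let $H,H'$ be Hilbert spaces, let $A\subseteq H$ be nonempty, and let $k\ge2$ be even. Every $2^{-30k}$-accurate map $f:A\to H'$ has a $(10/k^2)$-accurate outer extension defined on all of $H$.*

Taking $k$ proportional to $\log(1/\epsilon)$ gives item 3 of Section 1.2.

Throughout the section, $\epsilon=2^{-30k}$. Until the last paragraph of the proof, $A$ is finite and we extend $f$ to a finite set $B$ with $A\subseteq B\subseteq H$. We write $\iota$ for the inclusion into $H$, of $B$ or of $A$.

### 3.1 Reduction to quadratic inequalities

For real weights $w$ on the unordered pairs of $B$, put
$$Q_w(g)=\sum_{\{x,y\}}w(x,y)\,\|g(x)-g(y)\|^2 .$$
We write $Q_w(g,g')$ for the associated bilinear form. If $g$ is vector-valued and $g'$ is scalar-valued, then $Q_w(g,g')$ is a vector.

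**Lemma 3.2.** *Suppose that for every $w$ with $Q_{|w|}(\iota)=1$ there is an outer extension $g:B\to H'\oplus\ell_2$ of $f$ with $Q_w(g)<Q_w(\iota)+\eta$. Then $f$ has an $\eta$-accurate outer extension $B\to H'\oplus\ell_2$.*

*Proof.* Associate with each outer extension $g$ the vector with coordinates $\|g(x)-g(y)\|^2/\|x-y\|^2-1$. The set $\mathcal K$ of these vectors is convex. Indeed, let $g_1=(p_1,z_1)$ and $g_2=(p_2,z_2)$ be outer extensions, and let $\theta\in[0,1]$. The map
$$\Big(\theta p_1+(1-\theta)p_2,\ \ \sqrt{\theta(1-\theta)}\,(p_1-p_2),\ \ \sqrt\theta\,z_1,\ \ \sqrt{1-\theta}\,z_2\Big)$$
is an outer extension, and its last three components span a finite-dimensional space. Its squared distances are the $\theta$-weighted averages of those of $g_1$ and $g_2$.

Suppose that $\mathcal K$ misses the cube with coordinates in $[-\eta,\eta]$. Then some $c$ with $\|c\|_1=1$ satisfies $\langle c,\kappa\rangle\ge\eta$ for all $\kappa\in\mathcal K$. The weights $w(x,y)=c(x,y)/\|x-y\|^2$ contradict the hypothesis. ∎

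Fix $w$ with $Q_{|w|}(\iota)=1$. Choose strictly positive weights $v\ge|w|$ with $Q_v(\iota)\le2$, and write
$$S=Q_w,\qquad L=Q_v .$$
Our goal is an outer extension $g$ with
$$S(g)\le S(\iota)+9/k^2. \tag{1}$$

Let $U$ be the space of real functions on $B$ that vanish on $A$. The form $L$ is positive definite on $U$, and $|S|\le L$. So $U$ has an $L$-orthonormal basis $\{e_i\}$ that diagonalizes $S$, with eigenvalues $\lambda_i\in[-1,1]$.

If some $\lambda_i$ is negative, take any extension of $f$ and append a large multiple of $e_i$ as a new coordinate. This gives (1). We therefore assume that **all $\lambda_i$ lie in $[0,1]$.**

### 3.2 The energy function

Let $\phi$ be a map from $A$ into a Hilbert space. We will use $\phi=f$ and $\phi=\iota$. There is a unique extension $u_\phi$ of $\phi$ to $B$, with values in the same space, such that $L(u_\phi,e_i)=0$ for all $i$. Put $b_i^\phi=S(u_\phi,e_i)$.

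Every extension of $\phi$ into that space has the form $g=u_\phi+\sum_ie_i\xi_i$ with vectors $\xi_i$, and
$$L(g)=L(u_\phi)+\sum_i\|\xi_i\|^2,\qquad S(g)=S(u_\phi)+\sum_i\Big(2\langle b_i^\phi,\xi_i\rangle+\lambda_i\|\xi_i\|^2\Big). \tag{2}$$
Apply the inequality $|S(g,g')|^2\le L(g)L(g')$ to $u_\phi$ and $\sum_i e_ib_i^\phi$. It gives
$$\sum_i\|b_i^\phi\|^2\le L(u_\phi). \tag{3}$$

For $|t|<1$, let $E_\phi(t)$ be the minimum of $L(g)+tS(g)$ over these extensions. By (2),
$$E_\phi(t)=L(u_\phi)+tS(u_\phi)-t^2\sum_i\frac{\|b_i^\phi\|^2}{1+t\lambda_i}. \tag{4}$$
Up to sign, the Taylor coefficients of $E_\phi$ are $L(u_\phi)$, $S(u_\phi)$, and the *moments*
$$m_j(\phi)=\sum_i\lambda_i^{\,j}\,\|b_i^\phi\|^2,\qquad j\ge0 .$$

For $|t|<1$ the form $L+tS$ has nonnegative weights, so Kirszbraun's theorem controls it. We use this range of $t$ to learn about $S$ itself.

**Claim 3.3.** *For $|t|<1$ we have $|E_f(t)-E_\iota(t)|\le\epsilon E_\iota(t)\le4\epsilon$.*

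*Proof.* Extend $f$ to a $\sqrt{1+\epsilon}$-Lipschitz map $H\to H'$, and compose it with the minimizer for $E_\iota(t)$. The result extends $f$. As the weights are nonnegative, $E_f(t)\le(1+\epsilon)E_\iota(t)$. The same argument applied to $f^{-1}$ gives $E_\iota(t)\le E_f(t)/(1-\epsilon)$. Finally, $E_\iota(t)\le2L(\iota)\le4$. ∎

We need a standard fact about polynomials:

$(*)$ *If $P$ has degree at most $M$ and $|P|\le1$ on $[-1,1]$, then the absolute values of its coefficients sum to at most $3^{M+1}$.*

To see this, expand $P$ in the Chebyshev polynomials $T_l$. The coefficients of this expansion have absolute value at most $2$. By the recurrence $T_{l+1}(t)=2tT_l(t)-T_{l-1}(t)$, the absolute values of the coefficients of $T_l$ sum to at most $3^l$.

**Claim 3.4.** *The quantities $|S(u_f)-S(u_\iota)|$ and $|m_j(f)-m_j(\iota)|$, for $0\le j\le k-2$, are all at most $15\cdot6^k\,2^{-11k}$.*

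*Proof.* Write $E_f(t)-E_\iota(t)=\sum_jd_jt^j$. The quantities in question are $|d_1|,\ldots,|d_k|$. We have $L(u_\iota)\le2$ and $L(u_f)=E_f(0)\le3$. So (3) and (4) give $|d_j|\le5$ for all $j$.

Let $M=11k$, and note that $\epsilon\le6^{-M}$. For $|t|\le1/6$, the terms of degree greater than $M$ sum to at most $6^{-M}$ in absolute value. By Claim 3.3, the polynomial $\sum_{j\le M}d_j6^{-j}t^j$ is then bounded by $5\cdot6^{-M}$ on $[-1,1]$. Now $(*)$ yields $|d_j|\le15\cdot6^j\,2^{-M}$ for $j\le M$. ∎

### 3.3 A polynomial substitute for $1/\lambda$

By (2), the best choice for making $S(g)$ small is $\xi_i=-b_i/\lambda_i$. Claim 3.4 controls only polynomials of low degree in $\lambda_i$, so we replace $1/\lambda$ by such a polynomial. Put $\delta=4/k^2$.

**Lemma 3.5.** *There is a polynomial $p(\lambda)=\sum_{j\le k-2}p_j\lambda^j$ with $\sum_j|p_j|\le9^kk^2$ such that, for all $\lambda\in[0,1]$,*
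$$p(\lambda)\ge\frac1{\lambda+\delta}\qquad\text{and}\qquad\lambda\,p(\lambda)\le1 .$$

*Proof.* Write $\lambda=\sin^2\theta$. Then $\sin^2j\theta$ is a polynomial in $\lambda$ of degree $j$, divisible by $\lambda$. The normalized Fejér kernel is
$$F=\frac{\sin^2k\theta}{k^2\sin^2\theta}=1-\frac4{k^2}\sum_{j=1}^{k-1}(k-j)\sin^2j\theta .$$
Let $p=(1-F)/\lambda$. This is a polynomial of degree $k-2$, and $\lambda p\le1$ because $F\ge0$.

For the lower bound, pair the terms $j$ and $k-j$, and use $\sin^2j\theta+\sin^2(k-j)\theta\ge\frac12\sin^2k\theta$. Since $k$ is even, $\sum_j\min(j,k-j)=k^2/4$. Thus
$$1-F\;\ge\;\frac1{k^2}\sum_{j=1}^{k-1}\min(j,k-j)\,\sin^2k\theta\;=\;\frac{\sin^2k\theta}4\;=\;\frac{\lambda F}\delta .$$
Substituting $F=1-\lambda p$ gives $(\lambda+\delta)p\ge1$ for $\lambda>0$. By continuity this also holds at $0$.

Finally, $\sin^2j\theta\le j^2\lambda$ implies $0\le p\le k^2$ on $[0,1]$. Write $p(\lambda)=P(2\lambda-1)$ and apply $(*)$ to $P/k^2$. The substitution multiplies the sum of the absolute values of the coefficients by at most $3^{k-2}$. ∎

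### 3.4 The conclusion

Define
$$\Psi(\phi)=S(u_\phi)-\sum_ip(\lambda_i)\|b_i^\phi\|^2=S(u_\phi)-\sum_jp_j\,m_j(\phi).$$
We compare $S(g)$ with $S(\iota)$ in three steps.

First, let $g=u_f-\sum_ie_i\,p(\lambda_i)\,b_i^f$, which extends $f$. Since $\lambda p^2\le p$ on $[0,1]$, equation (2) gives
$$S(g)=S(u_f)-\sum_i\big(2p(\lambda_i)-\lambda_ip(\lambda_i)^2\big)\|b_i^f\|^2\;\le\;\Psi(f).$$

Second, by Claim 3.4 and Lemma 3.5,
$$|\Psi(f)-\Psi(\iota)|\le30k^2\,54^k\,2^{-11k}\le1/k^2 .$$
The last inequality holds because $30k^4\le37^k$ for $k\ge2$.

Third, write the inclusion of $B$ as $\iota=u_\iota+\sum_ie_i\xi_i$. By (2), completing squares,
$$S(\iota)+\delta L(\iota)\;\ge\;S(u_\iota)+\sum_i\Big(2\langle b_i^\iota,\xi_i\rangle+(\lambda_i+\delta)\|\xi_i\|^2\Big)\;\ge\;S(u_\iota)-\sum_i\frac{\|b_i^\iota\|^2}{\lambda_i+\delta}\;\ge\;\Psi(\iota).$$

Together these give $S(g)\le S(\iota)+2\delta+1/k^2$, which is (1). Lemma 3.2 with $\eta=10/k^2$ now proves the theorem for finite sets.

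For general $A$, fix $a_0\in A$. For every finite $B\subseteq H$ containing $a_0$, let $g_B:B\to H'\oplus\ell_2$ be a $(10/k^2)$-accurate outer extension of $f|_{A\cap B}$. Take an ultrafilter on these sets that contains $\{B:B\supseteq B_0\}$ for every finite $B_0$. For each $x\in H$ the family $(g_B(x))_{B\ni x}$ is bounded, so it defines a point $g(x)$ in the ultrapower of $H'\oplus\ell_2$. This ultrapower is a Hilbert space, and it contains $H'$ as the constant families. The map $g$ extends $f$ and is $(10/k^2)$-accurate. This proves Theorem 3.1. ∎

## 4 Prioritized embedding into $\ell_2$ with $(1+\epsilon)$ distortion

**Theorem 4.1.** *Let $0<\epsilon\le1$. Every finite or infinite sequence $x_1,x_2,\ldots$ in Hilbert space embeds into $\ell_2$ with distortion at most $1+\epsilon$ and prioritized dimension*
$$\beta(j)\le\ln j\cdot\exp\Big(O\big(\epsilon^{-1/2}+\epsilon^{-1/4}\sqrt{\ln\ln j}\,\big)\Big),\qquad j\ge3 .$$

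We first treat a single prefix of the sequence.

**Lemma 4.2.** *Let $0<\eta\le1$ and $N\ge2$. Let $Y$ be a set of at most $N$ points in a Hilbert space $H$, with $0\in Y$. There is an $\eta$-accurate map $T:H\to\mathbb R^D\oplus K$ with $T(0)=0$ and $T(Y)\subseteq\mathbb R^D\oplus\{0\}$, where $D\le e^{C/\sqrt\eta}\ln N$ and $C$ is an absolute constant.*

*Proof.* Choose an even $k=O(1/\sqrt\eta)$ with $10/k^2\le\eta$. By [JL], $Y$ has a $2^{-30k}$-accurate embedding into dimension $O(2^{60k}\ln N)$. Translate it so that $0$ is mapped to $0$, and apply Theorem 3.1. ∎

By Theorem 2.1, this bound on $D$ is optimal up to the value of $C$, for small $\eta$ and large $N$.

Extending one prefix after another would lose too much, since each step would turn an error $\eta$ into $1/\log^2(1/\eta)$. We instead apply Lemma 4.2 to the whole sequence in every phase, and only to the coordinates that are not yet committed.

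*Proof of Theorem 4.1.* Put $N_0=1$, and for $i\ge1$ put
$$N_i=\big\lfloor\exp\exp(i^2/\sqrt\epsilon)\big\rfloor,\qquad\eta_i=\frac{\epsilon}{4i^2}.$$
We construct maps $z_i$ from the sequence into Hilbert spaces, with $z_i$ vanishing on the first $N_i$ points. Start with $z_0(x)=x-x_1$.

Given $z_{i-1}$, apply Lemma 4.2 with accuracy $\eta_i$ to the $z_{i-1}$-images of the first $N_i$ points. Let $T_i$ be the resulting map, and write
$$T_i\circ z_{i-1}=(\varphi_i,z_i),\qquad\text{where $\varphi_i$ takes values in }\mathbb R^{D_i}.$$
Then $z_i$ vanishes on the first $N_i$ points. Since $T_i(0)=0$, the map $\varphi_i$ vanishes on the first $N_{i-1}$ points. The embedding is $\Phi=(\varphi_1,\varphi_2,\ldots)$.

*Bounding the distortion.* Passing from $(\varphi_1,\ldots,\varphi_{i-1},z_{i-1})$ to $(\varphi_1,\ldots,\varphi_i,z_i)$ multiplies each squared distance by a factor in $[1-\eta_i,1+\eta_i]$. On the first $N_i$ points, the latter map has the same distances as $\Phi$. The distortion is therefore at most
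$$\prod_i\Big(\frac{1+\eta_i}{1-\eta_i}\Big)^{1/2}\le\exp\Big(1.1\sum_i\eta_i\Big)\le e^{\epsilon/2}\le1+\epsilon .$$

*Bounding the dimension.* Let $N_{i-1}<j\le N_i$. The first $j$ points use only the blocks $\varphi_1,\ldots,\varphi_i$, so
$$\beta(j)\le\sum_{l\le i}D_l\le i\cdot\exp\big((2Ci+i^2)/\sqrt\epsilon\big).$$
For $j\ge3$ we have $\ln\ln j\ge(i-1)^2/\sqrt\epsilon$. This gives both $\beta(j)\le\ln j\cdot e^{O(i/\sqrt\epsilon)}$ and $i\le1+\epsilon^{1/4}\sqrt{\ln\ln j}$. The theorem follows. ∎

## 5 Remarks on extensions in finite dimension

Theorem 3.1 may add infinitely many coordinates. For subsets of $\mathbb R^n$ this can be avoided, while keeping the constant in the distortion absolute.

**Theorem 5.1.** *There is an absolute constant $\epsilon_0>0$ with the following property. If $A\subseteq\mathbb R^n$ and $f:A\to\mathbb R^m$ has distortion at most $1+\epsilon$, where $0<\epsilon\le\epsilon_0$, then $f$ has an outer extension $\mathbb R^n\to\mathbb R^{m+q}$ of distortion $1+O(1/\log^2(1/\epsilon))$. The number $q$ depends only on $n$ and $\epsilon$.*

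*Proof.* After scaling, Theorem 3.1 gives a $\delta$-accurate outer extension $g:\mathbb R^n\to\mathbb R^m\oplus K$, where $\delta=O(1/\log^2(1/\epsilon))$ is small. We may assume that $A$ is closed and nonempty. Let $r(x)=\operatorname{dist}(x,A)$ and $\Omega=\mathbb R^n\setminus A$.

Below, $O(\cdot)$ hides absolute constants, while $C$ denotes quantities depending only on $n$ and $\delta$. We use that a continuous map which vanishes on $A$, and is locally $\Lambda$-Lipschitz on $\Omega$, is $\Lambda$-Lipschitz.

*Smoothing the extension.* A suitable multiple of the regularized distance [St, Chapter VI, Theorem 2] is a smooth function $\rho$ on $\Omega$ with
$$r/C\le\rho\le r,\qquad\|\nabla\rho\|\le\delta/\sqrt n,\qquad\|\nabla^2\rho\|\le C/r .$$
Set $\rho=0$ on $A$. Let $I=[0,1]^n$, and define $g_1:\mathbb R^n\to L_2(I;\mathbb R^m\oplus K)$ by
$$g_1(x)(z)=g(x+\rho(x)z).$$
Identify $\mathbb R^m$ with the constant $\mathbb R^m$-valued functions. Then $g_1$ is an $O(\delta)$-accurate outer extension of $f$.

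Split $I$ into $C$ congruent cubes of diameter at most $\delta/n$. Let $\Pi$ be the orthogonal projection that averages over each cube, and let $g_2=\Pi g_1$.

**Claim 5.2.** *The map $g_1-g_2$ is $O(\sqrt\delta)$-Lipschitz.*

*Proof.* Fix $x\in\Omega$ and a unit vector $e$. The map $G(z)=g(x+\rho(x)z)/\rho(x)$ is $\delta$-accurate. Up to an error $O(\delta)$, the difference quotients of $g_1$ at $x$ in direction $e$ converge in $L_2$ to $\partial_eG$. It thus suffices to show that $\|(1-\Pi)\partial_eG\|=O(\sqrt\delta)$.

Let $\ell=1/(4n)$ and $c(y)=(G(y+\ell e)-G(y))/\ell$. For $t$ uniform in $[0,\ell]$ we have $c(y)=\mathbb E_t\,\partial_eG(y+te)$. Hence
$$\mathbb E_t\|\partial_eG(y+te)-c(y)\|^2=\mathbb E_t\|\partial_eG(y+te)\|^2-\|c(y)\|^2\le2\delta .$$
Put $\bar c(z)=\mathbb E_t\,c(z-te)$. Integrate the last bound over $y\in[-\ell,1+\ell]^n$, a set of volume less than $2$. By Jensen's inequality, $\|\partial_eG-\bar c\|_{L_2(I)}^2\le4\delta$. Since $\bar c$ is $O(n)$-Lipschitz, $\|(1-\Pi)\bar c\|=O(\delta)$. ∎

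By the claim and Pythagoras' theorem, $g_2$ is an $O(\delta)$-accurate outer extension of $f$. Write $g_2=(f_0,h)$, where $f_0$ takes values in $\mathbb R^m$ and $h$ in the orthogonal complement. Then $h$ is $2$-Lipschitz and vanishes on $A$, so $\|h\|\le2r$.

On $\Omega$, each component of $Dg_2(x)$ is an average of the bounded function $Dg$, with bounded Lipschitz weights, over a cube of side at least $r(x)/C$. This cube moves with speed at most $C$ as $x$ varies. Hence
$$\|Dh(x)-Dh(y)\|\le C\|x-y\|/r(x)\qquad\text{whenever }\|x-y\|\le r(x)/2. \tag{5}$$

*Reusing coordinates.* It remains to replace $h$ by a map into $\mathbb R^{C}$. We use a slowly varying partition of unity, as in Yu's property A [Yu].

Identify $x\in\Omega$ with the point $(x,r(x))$ of the hyperbolic upper half-space, and let $d$ be the hyperbolic distance. Since $r$ is $1$-Lipschitz, the formula for $d$ gives
$$r(x)\,r(y)\,d(x,y)^2\le2\|x-y\|^2. \tag{6}$$

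Let $\chi(t)=\cos(\pi t/2)$ on $[-1,1]$, and $\chi=0$ elsewhere. Put $\Lambda=2(n+1)/\delta$. For $\alpha=(b,a)\in\mathbb Z\times\mathbb Z^n$, define on the half-space
$$\psi_\alpha(x,r)=\chi\Big(\frac{\ln r}\Lambda-b\Big)\prod_{i=1}^n\chi\Big(\frac{x_i}{\Lambda e^{\Lambda(b+1)}}-a_i\Big).$$
Then $\psi=(\psi_\alpha)_\alpha$ is a unit vector of $\ell_2$ at every point, and it is $\delta$-Lipschitz with respect to $d$. Each support is within distance $1/\delta$ of at most $C$ others. So we can color the indices with $C$ colors, in such a way that supports of the same color are at distance at least $1/\delta$.

On the part of $\Omega$ in the support of $\psi_\alpha$, the function $r$ varies by a factor at most $C$, and the Euclidean diameter is at most $Cr$. Take a sufficiently fine net of $C$ points there. Let $V_\alpha$ be spanned by the values of $h$ and the ranges of $Dh$ at the net points, so that $\dim V_\alpha\le C$. By (5), the orthogonal projection $P_\alpha$ onto $V_\alpha$ satisfies, on this part of $\Omega$,
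$$\|h-P_\alpha h\|\le\delta r,\qquad\|Dh-P_\alpha Dh\|\le\delta. \tag{7}$$

Define three maps, all equal to zero on $A$. Let $h_1=(\psi_\alpha h)_\alpha$ and $h_2=(\psi_\alpha P_\alpha h)_\alpha$. To obtain $h_3$, embed each $V_\alpha$ isometrically in $\mathbb R^{C}$, and add up the components of $h_2$ that have the same color. Thus $h_3$ takes values in $\mathbb R^q$, where $q$ depends only on $n$ and $\delta$.

Each of the following replacements changes the squared distance between the images of $x$ and $y$ by $O(\delta)\|x-y\|^2$.

- **From $h$ to $h_1$.** The change is $\langle h(x),h(y)\rangle\,\|\psi(x)-\psi(y)\|^2$, or zero if one of the points is in $A$. By (6), it is at most $8\delta^2\|x-y\|^2$ in absolute value.
- **From $h_1$ to $h_2$.** The map $h_1$ is $O(1)$-Lipschitz. By (7) and the product rule, $h_1-h_2$ is $O(\delta)$-Lipschitz.
- **From $h_2$ to $h_3$.** Norms are unchanged, since at each point at most one index of each color is active. Inner products change only when $d(x,y)\ge1/\delta$. The change is then $O(r(x)r(y))$, which is $O(\delta^2)\|x-y\|^2$ by (6).

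So $(f_0,h_3):\mathbb R^n\to\mathbb R^{m+q}$ is an $O(\delta)$-accurate outer extension of $f$. ∎
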